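\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
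\numberwithin{equation}{section}

\begin{document}

\title[On the degree of Fano varieties]{On the degree of Fano varieties of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fano varieties, anticanonical degree, coindex, jets, slopes}

\begin{abstract}
We determine the asymptotic behaviour, leading constant included, of the maximum of $((-K_X)^n)^{1/n}$ over the $\Q$--factorial, log terminal Fano $n$--folds of Picard number one for which the Cartier divisors have a given index among the numerical classes of Weil divisors. For smooth varieties we lower the order of the classical bound from $n^2$ to $n^2/\log n$, and we bound the degree of the fundamental divisor by an explicit function of the coindex.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a Fano variety of dimension $n$ and Picard number one. Its most basic invariant is the anticanonical degree $(-K_X)^n$. To compare different dimensions, one normalizes it by setting
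$$\delta(X)=\big((-K_X)^n\big)^{1/n}.$$
For instance $\delta(\p^n)=n+1$. The problem of how large the degree can be goes back to the work of Fano and Iskovskikh on threefolds (see \cite{IP}). For smooth $X$ of any dimension, Nadel \cite{Na}, Campana \cite{Ca} and Koll\'ar, Miyaoka and Mori \cite{KMM1} proved, by means of chains of rational curves, that
$$\delta(X)\leq n(n+1).$$
Ran and Clemens \cite{RC} replaced rational curves with differential operators, and so were able to treat the problem for a class of singular Fano varieties, which they called \emph{unipolar}. For a smooth variety of index $i$ their bound has order $ni$. As far as we know, no general bound of order less than $n^2$ has been found since then, even for smooth varieties. In particular, the sharper estimates for the length of chains (see \cite{Wa}) do not give one.

Much more is known under additional hypotheses. The inequality $\delta(X)\leq n+1$, which is conjectured for all smooth $X$, is due to Hwang \cite{Hw} for $n=4$, to Fujita \cite{Fu} for K\"ahler--Einstein manifolds, and to Lyu and Zhang \cite{LZ} for manifolds with semistable tangent bundle.

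Here we solve the problem asymptotically for unipolar Fano varieties, with no stability hypothesis. For such a variety, let $t$ be the index of $\Pic(X)$ in the group of Weil divisors modulo numerical equivalence, so that $t=1$ if $X$ is smooth. Let $\Delta(n,t)$ be the supremum of $\delta(X)$ for given $n$ and $t$. We prove that, for every fixed $t$,
$$\Delta(n,t)\sim \frac{t\,n^2}{e\log n}\qquad (n\to\infty).$$
The upper bound is explicit and valid in every dimension. It follows from an estimate in which the dimension does not appear: if $t=1$, if $H$ is the ample generator of $\Pic(X)$ and if $-K_X\equiv (n+1-\sigma)H$ with $\sigma\geq1$, then
$$H^n<e\,\sigma^\sigma.$$
For even $\sigma$ this is optimal up to a factor $e\sigma^2$. For smooth varieties with $\sigma\leq3$, bounds independent of $n$ are known from the classifications of Kobayashi--Ochiai, Fujita and Mukai (see \cite{IP}).

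In more detail, \S\ref{sec:slopes} contains the restrictions we need on the Harder--Narasimhan slopes of the tangent sheaf. They rest on theorems of H\"oring \cite{Ho} and of Greb, Kebekus, Kov\'acs and Peternell \cite{GKKP}. In \S\ref{sec:lz} we recall the theorem of Lyu and Zhang. In \S\ref{sec:ext} we refine their jet filtration, so that each slope enters separately, and obtain Theorem \ref{thm:jets}. The degree bound is Theorem \ref{thm:bound} of \S\ref{sec:bound}. In \S\ref{sec:asy} we construct the varieties which match it, and we deduce the asymptotic formula (Theorem \ref{thm:asy}). For smooth varieties, minimal rational curves allow us to halve the constant (see Theorem \ref{thm:smooth} in \S\ref{sec:smooth}).

We stress that we do not prove the conjectured linear bound for smooth varieties. In fact, the order $n^2/\log n$ is attained even by locally factorial, terminal varieties (see Example \ref{ex:fact}), so any further gain in the order has to use smoothness in an essential way. We come back to this in \S\ref{sec:spec}.

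\section{Preliminaries and notation}

Varieties are complex, irreducible and projective, and $X$ always has dimension $n\geq2$. We write $X_{\rm reg}$ for its smooth locus, $T_X$ for its tangent sheaf and $\Omega_X^{[q]}$ for the sheaf of reflexive $q$--forms. Numerical equivalence is denoted by $\equiv$. Logarithms are natural, $\N$ contains $0$, and $\p(\mathscr E)$ parametrizes rank one quotients of $\mathscr E$. For singularities we follow \cite{KM}.

A \emph{Fano variety} is a normal variety with log terminal singularities and $-K_X$ ample. It is rationally connected (see \cite{Zh}). Moreover a numerically trivial Cartier divisor on it is linearly trivial, by the base point free theorem.

\begin{definition}
A Fano variety $X$ is \emph{unipolar} if it is $\Q$--factorial and has Picard number one. Then $\Pic(X)$ has an ample generator $H$, and we set
$$t(X)=[\,\Cl(X)/\!\equiv\ :\ \Z H\,].$$
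The \emph{index} $i(X)\in\Q$ is defined by $-K_X\equiv i(X)H$. If $t(X)=1$, the integer $\sigma(X)=n+1-i(X)$ is the \emph{coindex} of $X$.
\end{definition}

Intersecting with $H^{n-1}$ embeds $\Cl(X)/\!\equiv$ in $\Z$, so $t(X)$ is finite. We usually write $t,i,\sigma$. Each Weil divisor is numerically an integral multiple of $\frac1tH$, and in particular $ti\geq1$. One has
$$\delta(X)=i\,(H^n)^{1/n}.$$

Let $\mathscr E$ be a vector bundle of rank $n$ on a smooth curve. By the \emph{slopes} of $\mathscr E$ we mean the list of $n$ numbers in which the slope of each Harder--Narasimhan factor is repeated as many times as its rank. We will use that, on a curve, tensor products and symmetric and exterior powers of semistable bundles are semistable.

\section{The slopes of the tangent sheaf}\label{sec:slopes}

Let $X$ be a unipolar Fano variety and $D$ an ample $\Q$--divisor on $X$. For a torsion free sheaf $\GG$ we define $\deg_D(\GG)\in\Q$ by
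$$c_1(\GG)\equiv\deg_D(\GG)\,D.$$
Consider the Harder--Narasimhan filtration
\begin{equation}\label{eq:hn}
0=\FF_0\subset\FF_1\subset\ldots\subset\FF_s=T_X,
\end{equation}
which does not depend on $D$, and set $\QQ=T_X/\FF_{s-1}$.

\begin{definition}
The \emph{$D$--slopes} of $X$ are the numbers $\mu_1\geq\ldots\geq\mu_n$ obtained by listing $\deg_D(\GG)/\rk(\GG)$ exactly $\rk(\GG)$ times, for each factor $\GG$ of \eqref{eq:hn}. Their sum is $\deg_D(T_X)$.
\end{definition}

\begin{remark}\label{rem:res}
Let $C\subset X_{\rm reg}$ be a general complete intersection curve of sufficiently ample divisors. By the Mehta--Ramanathan theorem, in the form given by Flenner \cite{Fl} for normal varieties, \eqref{eq:hn} restricts to the Harder--Narasimhan filtration of $T_X|_C$. Hence the slopes of $T_X|_C$ are $(D\cdot C)\mu_1,\ldots,(D\cdot C)\mu_n$.
\end{remark}

The next two propositions bound the slopes from below and from above.

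\begin{proposition}\label{prop:low}
One has $\deg_H(\QQ)\geq\frac1t$. In particular, all slopes are positive.
\end{proposition}

\begin{proof}
It is enough to prove that $\deg_H(\QQ)>0$. This is clear if $\QQ=T_X$, so assume $q=\rk(\QQ)<n$. The dual $\mathscr A$ of $\det(\QQ)$ is a reflexive, rank one subsheaf of $\Omega_X^{[q]}$. The Bogomolov--Sommese theorem for log canonical varieties (\cite{GKKP}, Theorem 7.2) says that $\mathscr A$ has Kodaira--Iitaka dimension at most $q$. So $\mathscr A$ is not ample, i.e. $\deg_H(\QQ)\geq0$.

Suppose $\deg_H(\QQ)=0$. Then $\mathscr A$ is a torsion class in $\Cl(X)$. It becomes trivial on the associated cyclic cover $X'\to X$, which is \'etale in codimension one. Thus $X'$ is a Fano variety with a non--zero reflexive $q$--form. But a rationally connected, log terminal variety has no such form (\cite{GKKP}, Theorem 5.1).
\end{proof}

\begin{proposition}\label{prop:up}
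If $X\not\simeq\p^n$, the $H$--slopes of $X$ are at most $1$.
\end{proposition}

\begin{proof}
H\"oring's theorem \cite{Ho} states that, if $H$ is an ample Cartier divisor on a normal variety $X\not\simeq\p^n$, then $\Omega_X(H)$ is nef on a general complete intersection curve $C$ of high multiples of $H$. Hence its quotient $\FF_1^\vee(H)|_C$ has non--negative degree.
\end{proof}

We will combine these two bounds by means of the following lemma.

\begin{lemma}\label{lem:conv}
Assume that the $D$--slopes of $X$ are at most $1$ and that $\deg_D(\QQ)\geq\epsilon>0$. Set $b=n-\deg_D(T_X)$. Then $b\geq0$ and
$$\frac1{\mu_1\cdots\mu_n}\leq\Big(1+\frac b\epsilon\Big)^{b+\epsilon}.$$
\end{lemma}

\begin{proof}
We have $b=\sum_j(1-\mu_j)$, and all summands are non--negative. If $b=0$, all slopes equal $1$ and we are done. Let $b>0$, and set $a=\deg_D(\QQ)$ and $q=\rk(\QQ)$. The last $q$ summands add up to $q-a$, so $q\leq a+b$ and
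$$\mu_n=\frac aq\geq\frac a{a+b}\geq\frac\epsilon{\epsilon+b}=:\eta.$$
By the convexity of $-\log$ on $[\eta,1]$, for each $j$ we have
$$-\log\mu_j\leq\frac{1-\mu_j}{1-\eta}\,\log\frac1\eta.$$
Now sum over $j$ and note that $b/(1-\eta)=b+\epsilon$.
\end{proof}

\section{The theorem of Lyu and Zhang}\label{sec:lz}

When all slopes are equal, one has the following result (see \cite{LZ}).

\begin{theorem}[Lyu--Zhang]\label{thm:lz}
If $X$ is a smooth Fano variety and $T_X$ is slope semistable with respect to $-K_X$, then $\delta(X)\leq n+1$.
\end{theorem}

Equality holds for $\p^n$. It will be important for us that singular varieties of index one come close to the same bound.

\begin{example}\label{ex:heis}
Let $N\geq3$ be odd and let $\zeta$ be a primitive $N$--th root of unity. Let $G\subset{\rm GL}_N(\C)$ be the Heisenberg group, generated by
$$e_j\mapsto e_{j+1},\qquad e_j\mapsto\zeta^je_j\qquad(j\in\Z/N).$$
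Its centre and its commutator subgroup both consist of the scalars $\zeta^c$, and the quotient is $\overline G\simeq(\Z/N)^2$. Since $N$ is odd, $g^N=1$ for all $g\in G$. Set
$$Y_N=\p^{N-1}/\overline G,\qquad q=\dim(Y_N)=N-1.$$

A non--central $g\in G$ is conjugate to $\zeta^cg$ for some $\zeta^c\neq1$, and $\zeta^c$ has order at least $3$. So the eigenspaces of $g$ have dimension at most $N/3\leq N-2$, and the quotient map is \'etale in codimension one. It follows that $Y_N$ is a unipolar Fano variety and that $-K_{Y_N}$ pulls back to $\OO(N)$.

An element of $G$ fixing a point acts on the fibre of $\OO(-N)$ by the $N$--th power of one of its eigenvalues, hence trivially. Therefore $\OO(N)$ descends to a Cartier divisor $\Theta\equiv-K_{Y_N}$. On the other hand, the pull--back of a prime divisor of $Y_N$ is defined by a semi--invariant form for $G$. Its character is trivial on commutators, so its degree is divisible by $N$. In conclusion, $\Theta$ generates $\Cl(Y_N)/\!\equiv$, and
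$$t(Y_N)=i(Y_N)=1,\qquad\Theta^q=\frac{N^{N-1}}{N^2}=(q+1)^{q-2}.$$
\end{example}

\section{An extension of the theorem of Lyu and Zhang}\label{sec:ext}

Now we drop both semistability and smoothness. In the next statement $X$ need not be a Fano variety.

\begin{theorem}\label{thm:jets}
Let $X$ be a variety and let $C\subset X_{\rm reg}$ be a smooth projective curve. Assume that the slopes $\nu_1,\ldots,\nu_n$ of $T_X|_C$ are positive. Then for any ample line bundle $L$ on $X$ one has
$$L^n\leq\Big(1+\frac1n\Big)^n\,\frac{(L\cdot C)^n}{\nu_1\cdots\nu_n}.$$
\end{theorem}

\begin{proof}
As in \cite{LZ}, we filter the space of sections by jets and compare slopes. The idea of bounding the degree through positivity properties of the sheaves of differential operators comes from \cite{RC}. For $\alpha\in\R^n$ set $w(\alpha)=\sum_j\alpha_j\nu_j$.

\begin{claim}\label{claim:set}
For any line bundle $M$ on $X$ there is a set $A\subset\N^n$ with $h^0(X,M)$ elements such that
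$$\sum_{\alpha\in A}\big(M\cdot C-w(\alpha)\big)\geq0.$$
\end{claim}

\begin{proof}[Proof of the Claim]
Set $V=H^0(X,M)$ and let $\mathscr P$ be the restriction to $C$ of the bundle of $m$--jets of $M$ on $X_{\rm reg}$. Fix $x\in C$. For $m$ large, no non--zero element of $V$ has vanishing $m$--jet at $x$. Hence the Taylor map
$$V\otimes\OO_C\to\mathscr P$$
is an injective map of sheaves.

The bundle $\mathscr P$ has a filtration with factors $(\Sym^j\Omega_X\otimes M)|_C$, for $0\leq j\leq m$. Let $\GG_1,\ldots,\GG_s$ be the Harder--Narasimhan factors of $T_X|_C$, with slopes $\gamma_1,\ldots,\gamma_s$. The dual filtration of $\Omega_X|_C$ induces filtrations on its symmetric powers. We thus refine the filtration of $\mathscr P$ to one with factors
$$\mathscr P_J=\Sym^{j_1}\GG_1^\vee\otimes\ldots\otimes\Sym^{j_s}\GG_s^\vee\otimes M|_C,$$
where each $J=(j_1,\ldots,j_s)\in\N^s$ with $\sum_k j_k\leq m$ occurs once. The bundle $\mathscr P_J$ is semistable, of slope $M\cdot C-\sum_kj_k\gamma_k$.

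Intersect this filtration with $V\otimes\OO_C$. The resulting factors are subsheaves $\mathscr V_J\subseteq\mathscr P_J$, whose ranks $\rho_J$ add up to $\dim(V)$. By semistability,
\begin{equation}\label{eq:sum}
0=\deg(V\otimes\OO_C)=\sum_J\deg(\mathscr V_J)\leq\sum_J\rho_J\Big(M\cdot C-\sum_kj_k\gamma_k\Big).
\end{equation}

Divide $\{1,\ldots,n\}$ into $s$ blocks, the $k$--th one consisting of the indices $j$ with $\nu_j=\gamma_k$. The number of $\alpha\in\N^n$ whose sums over the blocks are $j_1,\ldots,j_s$ is exactly $\rk(\mathscr P_J)$, and each of them has $w(\alpha)=\sum_kj_k\gamma_k$. Choose $\rho_J$ of them for each $J$, and let $A$ be the set of all chosen elements. Then \eqref{eq:sum} is the required inequality.
\end{proof}

Set $d=L\cdot C>0$. Apply the claim to $M=L^{\otimes k}$, and put $u=(1+\frac1n)kd$. Writing $y_+=\max\{y,0\}$, we find
$$\frac{kd}n\,h^0(X,L^{\otimes k})=\sum_{\alpha\in A}(u-kd)\leq\sum_{\alpha\in A}\big(u-w(\alpha)\big)\leq\sum_{\alpha\in\N^n}\big(u-w(\alpha)\big)_+.$$
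Since the $\nu_j$ are positive, the last sum is finite. For $k\to\infty$ it is asymptotic to
$$\int_{\R_{\geq0}^n}\big(u-w(\alpha)\big)_+\,d\alpha=\frac{u^{n+1}}{(n+1)!\,\nu_1\cdots\nu_n}.$$
As $u=(n+1)\frac{kd}n$, this gives
$$h^0(X,L^{\otimes k})\leq\big(1+o(1)\big)\,\frac{u^n}{n!\,\nu_1\cdots\nu_n}.$$
The left hand side is asymptotic to $k^nL^n/n!$, and the theorem follows.
\end{proof}

\begin{corollary}\label{cor:jets}
Let $X$ be a unipolar Fano variety, $D$ an ample $\Q$--divisor, and $\mu_1,\ldots,\mu_n$ the $D$--slopes of $X$. Then
$$D^n\leq\Big(1+\frac1n\Big)^n\frac1{\mu_1\cdots\mu_n}.$$
\end{corollary}

\begin{proof}
The slopes are positive by Proposition \ref{prop:low}. Apply Theorem \ref{thm:jets} to a Cartier multiple of $D$ and to the curve of Remark \ref{rem:res}.
\end{proof}

\begin{remark}
Since $-K_X\equiv(\sum_j\mu_j)D$, the corollary can be written as
\begin{equation}\label{eq:amgm}
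\delta(X)\leq(n+1)\,\frac{(\mu_1+\ldots+\mu_n)/n}{(\mu_1\cdots\mu_n)^{1/n}}.
\end{equation}
So the bound of Theorem \ref{thm:lz} persists in the unstable case, once it is multiplied by the ratio between the arithmetic and the geometric mean of the slopes.
\end{remark}

\section{The degree bound}\label{sec:bound}

We are ready to prove the upper bounds announced in the introduction.

\begin{theorem}\label{thm:bound}
Let $X$ be a unipolar Fano variety of dimension $n$, with invariants $t$ and $i$. If $X\not\simeq\p^n$, then $b:=n-i\geq0$ and
\begin{equation}\label{eq:H}
H^n\leq\Big(1+\frac1n\Big)^n(1+tb)^{\,b+\frac1t}.
\end{equation}
In all cases one has
\begin{equation}\label{eq:delta}
\delta(X)\leq\frac{(n+1)\,(tn)^{1+\frac1{tn}}}{e\log(tn)}.
\end{equation}
\end{theorem}

\begin{proof}
For $X=\p^n$, inequality \eqref{eq:delta} holds because $n\geq e\log n$. Let $X\not\simeq\p^n$. By Propositions \ref{prop:low} and \ref{prop:up}, Lemma \ref{lem:conv} applies with $D=H$ and $\epsilon=\frac1t$. Together with Corollary \ref{cor:jets}, it yields \eqref{eq:H}.

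Since $ti\geq1$, we have $1+tb\leq tn$. Hence
$$\delta(X)=i\,(H^n)^{1/n}\leq\Big(1+\frac1n\Big)(tn)^{1+\frac1{tn}}\cdot i\,(tn)^{-i/n}.$$
For any $B>1$ one has
\begin{equation}\label{eq:max}
\max_{x>0}\ xB^{-x/n}=\frac n{e\log B}.
\end{equation}
Taking $B=tn$ we obtain \eqref{eq:delta}.
\end{proof}

\begin{corollary}\label{cor:coindex}
Let $X$ be a unipolar Fano variety with $t=1$ and coindex $\sigma\geq1$. Then $H^n<e\,\sigma^\sigma$.
\end{corollary}

\begin{proof}
This is \eqref{eq:H} with $b=\sigma-1$.
\end{proof}

\begin{remark}
A smooth Fano variety of index $n+1-\sigma$ has Picard number one as soon as $n>2\sigma$, by Wi\'sniewski's theorem \cite{Wi}. In this range, Corollary \ref{cor:coindex} therefore applies to all Fano manifolds. Since the Fano manifolds of dimension at most $2\sigma$ form a bounded family (see \cite{KMM2}), the degree of the fundamental divisor of any Fano manifold is bounded in terms of the coindex alone.
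\end{remark}

\section{The asymptotic theorem}\label{sec:asy}

To see that Theorem \ref{thm:bound} is sharp, we take cones with a vertex of suitable dimension. The construction is classical. It is close to the one with which Debarre produced smooth Fano varieties of Picard number two with $\delta$ of order $n^2/\log n$ (see \cite{De}, Chapter 5).

\begin{lemma}\label{lem:cone}
Let $Y$ be a unipolar Fano variety of dimension $q$, with $t(Y)=1$ and index $a$, and let $\Theta$ be the ample generator of $\Pic(Y)$. For all positive integers $t,m$ there is a unipolar Fano variety $X$ of dimension $n=q+m$ such that
$$t(X)=t,\qquad i(X)=m+\frac at,\qquad H^n=t^q\,\Theta^q.$$
If $Y$ is smooth, $t=1$ and $a\geq2$, then $X$ is locally factorial and terminal.
\end{lemma}

\begin{proof}
Let $\pi:P=\p(\OO_Y(t\Theta)\oplus\OO_Y^{\oplus m})\to Y$, with tautological class $\xi$. Consider the divisor
$$E=\p(\OO_Y^{\oplus m})\simeq Y\times\p^{m-1},\qquad E\sim\xi-t\pi^*\Theta.$$
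The class $\xi$ is semiample. Its section ring is $R[x_1,\ldots,x_m]$, where $R=\bigoplus_kH^0(Y,kt\Theta)$. The morphism
$$\phi:P\to X:=\Proj R[x_1,\ldots,x_m]$$
contracts $E$ onto $\p^{m-1}$ and is an isomorphism elsewhere. The sections $x_1,\ldots,x_m$ generate $\OO_P(\xi)$ along $E$, hence $\xi=\phi^*H$ for an ample Cartier divisor $H$. Since $\xi$ has degree one on the lines in the fibres of $\pi$, the class of $H$ is not divisible in $\Pic(X)$.

We have $\Cl(X)=\Cl(P)/\Z E\simeq\Cl(Y)$, and $H$ corresponds to $t\Theta$. Each Weil divisor on $Y$ is $\Q$--linearly equivalent to an integral multiple of $\Theta$. So $X$ is $\Q$--factorial, it has Picard number one, and $\Z H$ has index $t$ in $\Cl(X)/\!\equiv$. Moreover
$$K_P\equiv-(m+1)\xi+(t-a)\pi^*\Theta\equiv-\Big(m+\frac at\Big)\xi+\Big(\frac at-1\Big)E.$$
Thus $-K_X\equiv(m+\frac at)H$, and $E$ has discrepancy $\frac at-1>-1$. Locally, $(P,E)$ is the product of $Y$ with an affine space and a hyperplane in it. Therefore $X$ is log terminal. The equations $x_1=\ldots=x_m=0$ define a section of $\pi$ on which $\xi$ restricts to $t\Theta$, so $H^n=t^q\Theta^q$.

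If $Y$ is smooth and $t=1$, then $\Cl(X)=\Z H$, and $\phi$ is a resolution with discrepancy $a-1$. This proves the last assertion.
\end{proof}

\begin{theorem}\label{thm:asy}
Let $\Delta(n,t)$ be the supremum of $\delta(X)$ over the unipolar Fano varieties of dimension $n$ with $t(X)=t$. For every positive integer $t$ one has
$$\lim_{n\to\infty}\frac{\log n}{n^2}\,\Delta(n,t)=\frac te.$$
\end{theorem}

\begin{proof}
By \eqref{eq:delta}, the upper limit is at most $t/e$. For the opposite inequality, let $n$ be large and write $n=q+m$ with $q$ even and $|m-n/\log n|\leq1$. Apply Lemma \ref{lem:cone} to the variety $Y_{q+1}$ of Example \ref{ex:heis}. We get a variety $X$ with
$$\delta(X)>m\,t^{q/n}(q+1)^{(q-2)/n}=m\,t^{q/n}\,(q+1)\,(q+1)^{-(m+2)/n}.$$
As $n\to\infty$, we have $t^{q/n}\to t$, $q+1\sim n$ and $(q+1)^{-(m+2)/n}\to e^{-1}$. So the right hand side is asymptotic to $tn^2/(e\log n)$.
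\end{proof}

\begin{remark}
Corollary \ref{cor:coindex} is almost sharp as well. Let $\sigma\geq2$ be even. The variety $Y_{\sigma+1}$ and its cones with $t=1$ give, in every dimension $n\geq\sigma$, a variety of coindex $\sigma$ with
$$H^n=(\sigma+1)^{\sigma-2}.$$
\end{remark}

The varieties used so far are not locally factorial. This affects at most the constant, as the following example shows.

\begin{example}\label{ex:fact}
Let $Y$ be the moduli space of stable rank two bundles with fixed determinant of odd degree on a curve of genus $h+1\geq2$. It is a smooth Fano variety of dimension $q=3h$, with $\Pic(Y)=\Z\Theta$ and index $2$ (see \cite{Ra}). By \cite{Th} one has
$$\Theta^q=\frac{(3h)!}{(2h)!}\,4^h(4^h-2)\,|B_{2h}|,$$
where $B_{2h}$ is the Bernoulli number. Since $|B_{2h}|>2(2h)!/(2\pi)^{2h}$, we get
$$\Theta^q>q!\Big(\frac4{\pi^2}\Big)^h>(\kappa q)^q,\qquad\kappa=\frac1e\Big(\frac4{\pi^2}\Big)^{1/3}.$$
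Write $n=q+m$ with $q$ divisible by $3$ and $|m-n/\log n|\leq2$, and apply Lemma \ref{lem:cone} with $t=1$. This gives a locally factorial, terminal Fano variety $X$ of Picard number one with
$$\delta(X)>m(\kappa q)^{q/n}\sim\frac\kappa e\cdot\frac{n^2}{\log n},\qquad\frac\kappa e>\frac1{10}.$$
So $n^2/\log n$ is the exact order of growth in this class too.
\end{example}

\section{The smooth case}\label{sec:smooth}

Let now $X$ be a smooth Fano variety of Picard number one. Let $f:\p^1\to X$ be a general member of a dominating family of rational curves of minimal degree, and set $\lambda=\deg f^*(-K_X)$. Then $2\leq\lambda\leq n+1$ and
\begin{equation}\label{eq:std}
f^*T_X\simeq\OO(2)\oplus\OO(1)^{\oplus(\lambda-2)}\oplus\OO^{\oplus(n+1-\lambda)},
\end{equation}
the first summand being $T_{\p^1}$. Moreover the image of $f$ avoids any given closed subset of codimension at least two (see \cite{Ko}, IV.2.9 and II.3.7). By \cite{CMS}, one has $\lambda=n+1$ only if $X\simeq\p^n$.

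\begin{theorem}\label{thm:smooth}
In the above setting, assume $X\not\simeq\p^n$. Then
\begin{equation}\label{eq:smooth}
(-K_X)^n\leq\Big(1+\frac1n\Big)^n\lambda^n\Big(\frac{n+2-\lambda}2\Big)^{n+2-\lambda}.
\end{equation}
In particular, for $n\geq3$,
$$\delta(X)\leq\frac{(n+1)\,(n/2)^{1+\frac2n}}{e\log(n/2)}\sim\frac{n^2}{2e\log n}.$$
\end{theorem}

\begin{proof}
Set $D=-\frac1\lambda K_X$. We may assume that the sheaves in \eqref{eq:hn} are subbundles of $T_X$ along the image of $f$. Then $\deg_D(\GG)=\deg(f^*\GG)$ for each of these sheaves and for their quotients.

\begin{claim}\label{claim:sm}
The $D$--slopes of $X$ are at most $1$, and $\deg_D(\QQ)\geq2$.
\end{claim}

\begin{proof}[Proof of the Claim]
If $s=1$, the assertion is that $2\leq\lambda\leq n$. So let $s\geq2$ and set $\FF=\FF_{s-1}$.

The Lie bracket induces an $\OO_X$--linear map $\wedge^2\FF\to\QQ$. On the curve $C$ of Remark \ref{rem:res}, the bundle $\QQ|_C$ is semistable of positive slope. All slopes of $\FF|_C$, and hence all those of $\wedge^2\FF|_C$, are larger than this one. Therefore the map vanishes on $C$, and so everywhere. Thus $\FF$ is a foliation.

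Suppose $T_{\p^1}\subseteq f^*\FF$. Then the image of $f$ lies in a leaf, so Bott's connection gives a holomorphic connection on $f^*\QQ$. Hence $\deg(f^*\QQ)=0$, against Proposition \ref{prop:low}. We conclude that the map $T_{\p^1}\to f^*\QQ$ is non--zero.

Being a quotient of \eqref{eq:std}, the bundle $f^*\QQ$ has no summand of negative degree. We have just seen that it has one of degree at least $2$, so $\deg_D(\QQ)\geq2$. Furthermore $f^*\FF_1\cap T_{\p^1}=0$, so that $f^*\FF_1$ injects into $\OO(1)^{\oplus(\lambda-2)}\oplus\OO^{\oplus(n+1-\lambda)}$. Its degree is then at most its rank.
\end{proof}

By the claim, Lemma \ref{lem:conv} applies with $\epsilon=2$ and $b=n-\lambda$. Then Corollary \ref{cor:jets} gives \eqref{eq:smooth}. Since $\lambda\geq2$, we deduce
$$\delta(X)\leq\Big(1+\frac1n\Big)\Big(\frac n2\Big)^{1+\frac2n}\cdot\lambda\Big(\frac n2\Big)^{-\lambda/n},$$
and we finish by \eqref{eq:max} with $B=n/2$.
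\end{proof}

\begin{remark}
For $\lambda=2$ and for $\lambda=n$, the right hand side of \eqref{eq:smooth} is exactly $(n+1)^n$. If $n-\lambda=o(n/\log n)$, then \eqref{eq:smooth} gives $\delta(X)\leq(1+o(1))\,n$. If $\lambda\geq cn$ for a fixed $c\in(0,1)$, it gives $\delta(X)=O(n^{2-c})$. Since $\lambda$ is at least the pseudoindex of $X$, and hence at least the index, the last two statements also hold with either of these in place of $\lambda$.
\end{remark}

\section{Speculations}\label{sec:spec}

The main question we leave open is the classical one.

\begin{conjecture}\label{conj}
If $X$ is a smooth Fano variety of dimension $n$ and Picard number one, then $\delta(X)\leq n+1$.
\end{conjecture}

By \eqref{eq:amgm}, a bound linear in $n$ would follow from a property much weaker than semistability of $T_X$. It would be enough that the geometric mean of the slopes be at least a fixed fraction of their arithmetic mean.

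This property fails for the cones of Example \ref{ex:fact}, whose singular locus has codimension about $n$. These cones are smooth along a general complete intersection curve, and their class group is generated by an ample Cartier divisor. It therefore seems likely that a proof of Conjecture \ref{conj} will have to use the smoothness of $X$ at special points, such as the singular points of the foliation $\FF_{s-1}$.

\end{document}
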